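\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\mk}{\mathfrak{m}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\spmod}[1]{\;(\mathrm{mod}\;#1)}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Fundamental geodesics near the Markov bound}
\author{Claude}
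\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that infinitely many real quadratic fields have an ideal class in which every integral ideal has norm greater than $\sqrt D/3.04$, where $D$ is the discriminant of the field. By Markov's theorem, $3.04$ cannot be replaced by a number smaller than $3$. It follows that infinitely many fundamental closed geodesics on the modular surface have all partial quotients at most $2$, which is the optimal bound. Under the $abc$ conjecture, we replace $3.04$ by any number larger than $3$. The main tool is a squarefree sieve for random products in $\SL_2(\Z)$, whose range of validity does not depend on the size of the spectral gap.
\end{abstract}

\maketitle

\section{Introduction}

By Minkowski's theorem, every ideal class of a real quadratic field of discriminant $D$ contains an integral ideal of norm $O(\sqrt D)$. It is natural to ask how close this comes to being sharp. We measure this by the \emph{Markov value} of a class $\cc$,
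\[
\mk(\cc)=\frac{\sqrt D}{\min\{N\mathfrak a : \mathfrak a\in\cc,\ \mathfrak a\text{ integral}\}}.
\]
The class also gives rise to a periodic continued fraction and to a closed geodesic on the modular surface, which reaches height $\mk(\cc)/2$ in the standard fundamental domain. The closed geodesics that come from ideal classes of fields, as opposed to non-maximal orders, are called \emph{fundamental}.

Markov showed that, for each $c<3$, only finitely many classes have $\mk(\cc)\le c$. Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV} asked whether there is any $c$ for which there are infinitely many. Bourgain and Kontorovich \cite{BK2} proved that there is. Their argument needs the partial quotients to range up to a large, unspecified bound. This leaves open how low infinitely many fundamental geodesics can lie, and in particular whether the partial quotients $1$ and $2$ are enough. We show that they are, and we locate the threshold for $c$ in the interval $[3,3.04]$.

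\begin{thm}\label{thm:main}
For all sufficiently large $X$, at least $X^{1/6}$ real quadratic fields of discriminant at most $X$ have an ideal class $\cc$ with
\[
\mk(\cc)<3.04
\]
and with all partial quotients in $\{1,2\}$.
\end{thm}

Thus infinitely many fundamental geodesics stay below height $1.52$, whereas only finitely many stay below any fixed height smaller than $1.5$.

\begin{cor}\label{cor:two}
The least $A$ for which infinitely many fundamental geodesics have all partial quotients at most $A$ is $A=2$. For large $X$, at least $X^{0.26}$ real quadratic fields of discriminant at most $X$ have a class with partial quotients in $\{1,2\}$.
\end{cor}

We are not able to close the gap between $3$ and $3.04$ unconditionally. The $abc$ conjecture closes it.

\begin{thm}\label{thm:abc}
Assume the $abc$ conjecture. For every $c>3$, infinitely many real quadratic fields have an ideal class $\cc$ with $\mk(\cc)<c$.
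\end{thm}

These results come from a theorem on random matrix products. Let $\mu$ be a finitely supported probability measure on $\SL_2(\Z)$. We assume throughout that $\mu(I)>0$ and that the group $\Gamma$ generated by $\supp\mu$ is not virtually cyclic. Let $\gamma_n=\omega_1\cdots\omega_n$, where the $\omega_i$ are independent with law $\mu$, and let
\[
h=\lim_{n\to\infty}\frac{H(\mu^{*n})}{n},\qquad \lambda=\lim_{n\to\infty}\frac{\E\log\norm{\gamma_n}}{n}
\]
be the entropy and the Lyapunov exponent. Let $\gamma_\infty$ be a Haar-random element of the closure $\widehat\Gamma$ of $\Gamma$ in $\SL_2(\widehat\Z)$.

\begin{thm}\label{thm:sqfree}
Assume either that $3h>2\lambda$ or that the $abc$ conjecture holds. Let $u_1,v_1,\dots,u_k,v_k\in\Z^2$ be primitive and let $r\ge1$. Then, as $n\to\infty$,
\begin{multline*}
\Pr\big(\gamma_n\equiv I\spmod r\text{ and every }u_i\cdot\gamma_nv_i\text{ is squarefree}\big)\\
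\longrightarrow\Pr\big(\gamma_\infty\equiv I\spmod r\text{ and }p^2\nmid u_i\cdot\gamma_\infty v_i\text{ for all $i$ and all primes $p$}\big).
\end{multline*}
\end{thm}

The ratio $h/2\lambda$ plays the role of the dimension of the limit set, so the unconditional hypothesis says that this dimension exceeds $1/3$. On the way we show that $h/2\lambda$ is an exponent of distribution for the entries of $\gamma_n$ (Theorem~\ref{thm:level}). This has a further consequence.

\begin{cor}\label{cor:P2}
Infinitely many integers with at most two distinct prime factors are denominators of finite continued fractions with partial quotients in $\{1,2\}$.
\end{cor}

\subsection*{Related works}

The first candidates for low-lying fundamental geodesics, suggested by Sarnak, were those attached to Markov triples, which have Markov value below $3$. It is not known whether infinitely many of them are fundamental. This question was the starting point of the affine sieve of Bourgain, Gamburd and Sarnak \cite{BGS}; see \cite{BK2,BK3} for the history.

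Bourgain and Kontorovich \cite{BK2} sieve for squarefree values of $\tr(\gamma)^2-4$ in the semigroup of continued fractions with partial quotients at most $A$. They compare this semigroup with all of $\SL_2(\Z)$, and so they need its dimension to be close to $1$. In return they obtain more fields than we do, namely $X^{1/2-\eps}$, and many classes in each field. They treat reciprocal geodesics in \cite{BK3}, again for large $A$. Their local--global conjecture for traces \cite{BK4} predicts the value $A=2$ of Corollary~\ref{cor:two}.

Low-lying geodesics defined over a fixed field were constructed by McMullen \cite{McM} and Mercat \cite{Mer}. Only finitely many of those can be fundamental. Guan, Wu and Wu \cite{GWW} recently approximated invariant measures by closed geodesics, imposing conditions on the field rather than on the order.

As for Corollary~\ref{cor:P2}, Hensley \cite{Hen} conjectured that every large integer is such a denominator. With partial quotients up to $5$, almost every integer is a denominator, by Huang's refinement \cite{Huang} of \cite{BKZ}.

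\subsection*{Idea of the proof and structure of the paper}

We avoid sieving the trace of a general word. Instead we use periods of the form $1\,w\,1\,w^*$, where $w^*$ is the reverse of $w$. For such a period, $\tr^2-4$ is the product of four linear forms in the matrix of $w$. The splitting of the discriminant for a symmetric period is classical, and Mercat \cite{Mer} also builds his examples from palindromes and symmetric matrices. What matters here is that each factor is a matrix coefficient $\xi=u\cdot\gamma_nv$, and that it suffices to make each factor squarefree separately.

The condition $q\mid\xi$ says that $\gamma_n$ maps one given point of the projective line modulo $q$ to another. We cut the product into two long outer factors and a short middle factor, a decomposition that also appears in \cite{BK2}. By Cauchy--Schwarz, the error term is controlled by the probability that two independent copies of an outer factor collide modulo $q$. A collision means that $q$ divides a certain integer, so the sum of these probabilities over $e^{(h/2-\eps)n}$ moduli is only $e^{o(n)}$. Any spectral gap for the middle factor now gives an exponential saving. Summing collision probabilities in this way, and taking the saving from a separate block, is a technique used for roots of random polynomials by Breuillard and Varj\'u \cite{BV}, and for double roots by Blachar, Breuillard and Kozma \cite{BBK}. A related average over integer moduli appears in Eberhard and Varj\'u \cite{EV}.

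The resulting estimate depends on the number of moduli and not on their size. Suppose that $\xi=mp^2$. Since $|\xi|$ is at most about $e^{\lambda n}$, one of $p$ and $|m|$ is at most about $e^{\lambda n/3}$. If it is $p$, we use the modulus $p^2$. Otherwise we switch to the modulus $m$, as in Hooley's work on power-free values \cite{Hoo}, and show that $\xi/m$ is rarely a square. Both cases are within reach when $h/2>\lambda/3$. Finally, there is a set of continued fractions with Markov values below $3.04$ whose dimension is slightly larger than $1/3$.

The background is collected in \S\ref{sec:prelim}. We prove the mixing estimate in \S\ref{sec:mixing} and Theorem~\ref{thm:sqfree} in \S\ref{sec:squares}. The fields are constructed in \S\ref{sec:palindromes}, and the remaining results are deduced in \S\ref{sec:proof}.

\subsection*{Notations}

Matrix norms are Euclidean operator norms, and $L$ is the maximum of $\log\norm g$ over $g\in\supp\mu$. The letters $p$ and $\ell$ denote primes, $\tau$ is the divisor function, $\rad$ is the radical, and $\phi=(1+\sqrt5)/2$. Implied constants may depend on $\mu$, on $\eps$ and on the fixed vectors $u,v$. We always take $n$ to be sufficiently large.

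\section{Preliminaries}\label{sec:prelim}

\subsection{Random products}

The first fact is due to Kaimanovich and Vershik \cite{KV} for the entropy, and to Furstenberg and Kesten \cite{FK} for the norm.

\begin{fact}\label{fact:typical}
Almost surely, $-\frac1n\log\mu^{*n}(\gamma_n)\to h$ and $\frac1n\log\norm{\gamma_n}\to\lambda$.
\end{fact}

The group $\Gamma$ contains a free group of rank two, so it is Zariski dense in $\SL_2$. We may therefore use strong approximation \cite{MVW,Nori} and the theorem of Bourgain and Varj\'u \cite[Theorem 1]{BoV}.

\begin{fact}\label{fact:expansion}
There is $q_0\ge1$ such that $\widehat\Gamma$ contains every element of $\SL_2(\widehat\Z)$ congruent to $I$ modulo $q_0$. Moreover, the Cayley graphs of the reductions of $\Gamma$ modulo $q$, with respect to a fixed finite symmetric generating set, form an expander family as $q$ runs over all positive integers.
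\end{fact}

Since $\mu(I)>0$, the convolution of $\mu$ with its reflection charges every element of $\supp\mu$ and its inverse. Hence there is $\rho=\rho(\mu)<1$ with the following property. If $\Omega$ is a finite transitive $\Gamma$-set on which the action factors through reduction modulo some integer, then
\begin{equation}\label{eq:gap}
\norm{\mu*f}_2\le\rho\norm f_2\qquad\text{for all $f\in\ell^2(\Omega)$ with }\textstyle\sum f=0.
\end{equation}
In particular, $\gamma_n$ converges in law to $\gamma_\infty$ modulo every fixed integer. Applying \eqref{eq:gap} to arbitrarily large quotients of $\Gamma$ gives $\mu^{*n}(g)\le\rho^n$ for all $g$, and so $h>0$.

By Fact~\ref{fact:expansion}, the $p$-adic components of $\gamma_\infty$ with $p\nmid q_0$ are Haar distributed in $\SL_2(\Z_p)$. They are independent of each other and of the remaining components. For primitive $u,v\in\Z^2$, put $\beta(q)=\Pr(q\mid u\cdot\gamma_\infty v)$. The projective line over $\Z/q\Z$ has at least $q$ points and $\widehat\Gamma$ has finite index, so
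\begin{equation}\label{eq:beta}
\beta(q)\ll\frac1q\quad\text{for all }q,\qquad\beta(p^j)=\frac1{p^{j-1}(p+1)}\quad\text{for }p\nmid q_0.
\end{equation}

\begin{lem}\label{lem:stabilizer}
Fix a primitive $v\in\Z^2$. Only $O(n)$ matrices $g$ with $gv=\pm v$ are products of at most $2n$ elements of $\supp\mu$ and their inverses.
\end{lem}

\begin{proof}
Such a matrix has the form $\pm U^j$, for a unipotent $U$ depending only on $v$. The group $\SL_2(\Z)$ is virtually free, so its infinite cyclic subgroups are undistorted. Therefore $|j|\ll n$.
\end{proof}

\subsection{Continued fractions and ideal classes}

For a word $w=a_1\cdots a_k$ in the positive integers, write
\[
g_w=g_{a_1}\cdots g_{a_k},\qquad g_a=\begin{pmatrix}a&1\\1&0\end{pmatrix},\qquad w^*=a_k\cdots a_1.
\]
The map $w\mapsto g_w$ is injective and $g_{w^*}=g_w^T$. The top left entry of $g_w$ is the denominator of $[0;a_1,\dots,a_k]$. We have $\norm{g_1}=\phi$ and $\norm{g_2}=1+\sqrt2$. Powers of a letter denote repetition, so that $1^32^2=11122$.

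Let $w$ be nonempty and of even length, and write $g_w=\smat abcd$. Put $e=\gcd(b,c,d-a)$. The primitive form
\[
f_w(x,y)=\frac{cx^2+(d-a)xy-by^2}{e}
\]
has nonsquare discriminant $D=((\tr g_w)^2-4)/e^2$. One root of $f_w(x,1)$ is the continued fraction with period $w$.

If $D$ is a fundamental discriminant, then the values of $|f_w|$ on $\Z^2\setminus\{0\}$ are the norms of the integral ideals in a class $\cc$ of $\Q(\sqrt D)$. We then say that $\cc$ has period $w$. The following is Perron's formula; see \cite[Chapter 1]{CF}, where Markov's theorem can also be found.

\begin{fact}\label{fact:perron}
If $\cc$ has period $w$, and $(a_i)_{i\in\Z}$ is the periodic extension of $w$, then
\[
\mk(\cc)=\max_i\big(a_i+[0;a_{i+1},a_{i+2},\dots]+[0;a_{i-1},a_{i-2},\dots]\big).
\]
\end{fact}

\section{Mixing estimates for matrix coefficients}\label{sec:mixing}

In this section and the next we fix primitive vectors $u,v\in\Z^2$, and write $\xi_n=u\cdot\gamma_nv$ and $\xi_\infty=u\cdot\gamma_\infty v$. We show that $\xi_n$ is divisible by $q$ with the expected probability, on average over an arbitrary set of moduli of controlled cardinality. We also keep track of $\gamma_n$ modulo a second integer $r$, which is allowed to depend on $q$.

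\begin{thm}\label{thm:level}
Let $0<\eps<h/2$. There are $c>0$ and events $G_n$, with $\Pr(G_n)\to1$ and $\norm{\gamma_n}\le e^{(\lambda+\eps)n}$ on $G_n$, such that the following holds. Write $\Pr_n=\Pr(\,\cdot\mid G_n)$ and
\[
E_n(q)=\sup_{r\ge1,\ g\in\Gamma}\Big|\Pr_n\big(q\mid\xi_n,\ \gamma_n\equiv g\spmod r\big)-\Pr\big(q\mid\xi_\infty,\ \gamma_\infty\equiv g\spmod r\big)\Big|.
\]
Then, for every set $\QQ$ of at most $Q=e^{(h/2-\eps)n}$ positive integers,
\[
\sum_{q\in\QQ}E_n(q)\ll e^{-cn}.
\]
\end{thm}

\begin{proof}
Let $\eta>0$ be small in terms of $\eps$ and $\mu$. Put $m=\lfloor(1-\eta)n/2\rfloor$ and $k=n-2m$, so that $\eta n\le k\le\eta n+2$. Write $\gamma_n=YWZ$, where $Y$, $W$ and $Z$ are the products of the first $m$, the next $k$ and the last $m$ steps. Let $G_n$ be the event that both $Y$ and $Z$ lie in
\[
\big\{g:\ \mu^{*m}(g)\le e^{-(h-\eta)m},\ \norm g\le e^{(\lambda+\eta)m}\big\}.
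\]
By Fact~\ref{fact:typical}, $\Pr(G_n)\to1$. Under $\Pr_n$ the three factors are still independent, and $W$ has law $\mu^{*k}$. If $\eta$ is small enough, then $\norm{\gamma_n}\le e^{(\lambda+\eta)n+Lk}\le e^{(\lambda+\eps)n}$ on $G_n$, and
\begin{equation}\label{eq:atoms}
\max_g\Pr_n(Y=g)=\max_g\Pr_n(Z=g)\le2e^{-(h-\eta)m}\le\frac1Q.
\end{equation}

We first bound $E_n(q)$ for a single $q$. Fix $r$ and $g$. Let $\Gamma$ act on the left on $\mathbf P^1(\Z/q\Z)\times\SL_2(\Z/r\Z)$, and let $\Omega$ be the orbit of $o=([v],I)$. Let $u^\perp$ be the rotation of $u$ by a right angle, and put $o^*=([u^\perp],g)$. A primitive vector $y$ satisfies $q\mid u\cdot y$ if and only if $[y]=[u^\perp]$ modulo $q$. The two events in the definition of $E_n(q)$ are therefore $\gamma_no=o^*$ and $\gamma_\infty o=o^*$.

If $o^*\notin\Omega$, both events have probability zero. Otherwise the second has probability $1/|\Omega|$. Let $\nu$ and $\nu'$ be the laws of $Zo$ and $Y^{-1}o^*$ under $\Pr_n$. The first event is $WZo=Y^{-1}o^*$, so \eqref{eq:gap} and Cauchy--Schwarz give
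\[
\left|\Pr_n(\gamma_no=o^*)-\frac1{|\Omega|}\right|=\left|\left\langle\mu^{*k}*\Big(\nu-\frac1{|\Omega|}\Big),\nu'\right\rangle\right|\le\rho^k\norm\nu_2\norm{\nu'}_2.
\]
Let $\widetilde Y,\widetilde Z$ be independent copies of $Y,Z$ under $\Pr_n$, and put
\[
\Delta=\det(Zv,\widetilde Zv),\qquad\Delta'=\det(Y^{-1}u^\perp,\widetilde Y^{-1}u^\perp).
\]
Then $\norm\nu_2^2=\Pr_n(Zo=\widetilde Zo)\le\Pr_n(q\mid\Delta)$, and similarly $\norm{\nu'}_2^2\le\Pr_n(q\mid\Delta')$. These bounds do not involve $r$ or $g$. Hence
\begin{equation}\label{eq:single}
E_n(q)\le\rho^k\big(\Pr_n(q\mid\Delta)+\Pr_n(q\mid\Delta')\big).
\end{equation}

We now sum over $q$. Since $Zv$ and $\widetilde Zv$ are primitive, $\Delta=0$ forces $Z^{-1}\widetilde Zv=\pm v$. Given $Z$, this leaves $O(n)$ possibilities for $\widetilde Z$, by Lemma~\ref{lem:stabilizer}. Thus $\Pr_n(\Delta=0)\ll n/Q$ by \eqref{eq:atoms}. If $\Delta\ne0$, then $|\Delta|\le e^{O(n)}$, and the divisor bound gives $\tau(|\Delta|)\le e^{o(n)}$. It follows that
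\[
\sum_{q\in\QQ}\Pr_n(q\mid\Delta)\le|\QQ|\,\Pr_n(\Delta=0)+e^{o(n)}\le e^{o(n)}.
\]
The same holds for $\Delta'$, because $\Delta'=0$ forces $\widetilde YY^{-1}u^\perp=\pm u^\perp$. By \eqref{eq:single}, the sum of the $E_n(q)$ is at most $\rho^{\eta n}e^{o(n)}$, which proves the theorem.
\end{proof}

\section{Large square divisors}\label{sec:squares}

Theorem~\ref{thm:sqfree} will follow from the next estimate.

\begin{prop}\label{prop:tail}
Assume either that $3h>2\lambda$ or that the $abc$ conjecture holds. Then
\[
\lim_{z\to\infty}\limsup_{n\to\infty}\Pr\big(p^2\mid\xi_n\text{ for some }p>z\big)=0.
\]
\end{prop}

We prepare the proof with three lemmas. The first two hold for every $\mu$, and in them $\eps$, $Q$ and $\Pr_n$ are as in Theorem~\ref{thm:level}.

\begin{lem}\label{lem:small-p}
For every $z\ge1$,
\[
\Pr_n\big(p^2\mid\xi_n\text{ for some }z<p\le Q\big)\ll\frac1z+e^{-cn}.
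\]
\end{lem}

\begin{proof}
Apply Theorem~\ref{thm:level} to $\QQ=\{p^2:z<p\le Q\}$ with $r=1$, and use \eqref{eq:beta}.
\end{proof}

\begin{lem}\label{lem:small-m}
We have
\[
\Pr_n\big(\xi_n=my^2\text{ for some $m,y\in\Z$ with }1\le|m|\le Q\big)\ll n^{-3}.
\]
\end{lem}

\begin{proof}
Fix $m$ and put $j=\lceil10\log n\rceil$. The integer $6mq_0$ has $O(n)$ prime factors, so we can choose $j$ primes $\ell\le n^2$ that do not divide it. Let $r$ be their product. Then $r\le e^{O(\log^2n)}$.

Call $g\in\SL_2(\Z/r\Z)$ \emph{compatible} if, for every $\ell\mid r$, the residue of $u\cdot gv$ modulo $\ell$ is $m$ times a square, possibly zero. If $\xi_n=my^2$, then $m\mid\xi_n$ and $\gamma_n$ is compatible. There are at most $r^3$ compatible classes, so
\[
\Pr_n(\xi_n=my^2\text{ for some }y)\le\Pr(m\mid\xi_\infty,\ \gamma_\infty\text{ is compatible})+r^3E_n(|m|).
\]
For $\ell\mid r$, the vector $\gamma_\infty v$ is uniformly distributed among the nonzero vectors modulo $\ell$. Hence $\xi_\infty$ takes each residue modulo $\ell$ with probability at most $\ell/(\ell^2-1)$. Since $\ell\ge5$, the condition at $\ell$ holds with probability at most
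\[
\frac{\ell+1}2\cdot\frac\ell{\ell^2-1}=\frac\ell{2(\ell-1)}\le\frac58.
\]
These $j$ conditions are independent of each other and of the event $m\mid\xi_\infty$. The main term is therefore at most $(5/8)^j\beta(|m|)\ll n^{-4}/|m|$. Summing over $m$ and applying Theorem~\ref{thm:level} to $\QQ=\{1,\dots,\lfloor Q\rfloor\}$, we obtain the bound
\[
O(n^{-4}\log Q)+e^{O(\log^2n)}e^{-cn}\ll n^{-3}.\qedhere
\]
\end{proof}

The third lemma is needed only for the conditional statements. It uses the following consequence of the $abc$ conjecture, in the form given by Granville \cite[Theorem 5]{Gra}. If $F\in\Z[x_1,x_2]$ is homogeneous of degree $k$ and has no repeated factor, then
\begin{equation}\label{eq:abc}
\rad F(y)\gg_F|y|^{k-3}\qquad\text{for all primitive $y\in\Z^2$ with }F(y)\ne0.
\end{equation}

\begin{lem}\label{lem:abc}
Assume the $abc$ conjecture. For every $\kappa>0$,
\[
\Pr\big(p^2\mid\xi_n\text{ for some }p>e^{\kappa n}\big)\to0.
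\]
\end{lem}

\begin{proof}
Fix a prime $\ell\nmid q_0$. The vector $\gamma_\infty^Tu$ lies on a given line modulo $\ell$ with probability $1/(\ell+1)$. We can therefore fix $t$ such that $\gamma_t^Tu$ lies on any given rational line with probability at most $2/\ell$. Let $z_1,\dots,z_k$ be the possible values of $\gamma_t^Tu$, taken up to sign. They are primitive, so the form $F(y)=\prod_i(z_i\cdot y)$ has no repeated factor.

Put $y=\omega_{t+1}\cdots\omega_nv$. Then $\xi_n=\pm z_i\cdot y$, where the index $i$ is independent of $y$ and takes each value with probability at most $2/\ell$. For each fixed $i$ and $q$ we have $\limsup_n\Pr(z_i\cdot y=0)\ll1/q$, by \eqref{eq:beta}. Hence $\Pr(F(y)=0)\to0$.

Suppose that $F(y)\neq0$, and that $B$ of the $k$ factors $z_i\cdot y$ are divisible by the square of a prime larger than $e^{\kappa n}$. By \eqref{eq:abc},
\[
e^{\kappa Bn}\le\frac{|F(y)|}{\rad F(y)}\ll_F|y|^3\ll e^{3Ln}.
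\]
Thus $B\le3L/\kappa+1$ for large $n$. The limit superior of the probability in the lemma is therefore at most $2(3L/\kappa+1)/\ell$, and we let $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tail}]
Suppose first that $3h>2\lambda$. Choose $\eps>0$ with $3(h/2-\eps)>\lambda+\eps$, so that $|\xi_n|\le Q^3$ on $G_n$. Suppose that $G_n$ holds and that $p^2\mid\xi_n$ for some $p>z$. If $p\le Q$ or $\xi_n=0$, then the event of Lemma~\ref{lem:small-p} occurs. Otherwise $\xi_n=mp^2$ with $1\le|m|\le Q$, and the event of Lemma~\ref{lem:small-m} occurs. Since $\Pr(G_n)\to1$, the limit superior is $O(1/z)$.

Under the $abc$ conjecture, we take $\eps=h/4$ and combine Lemma~\ref{lem:small-p} with Lemma~\ref{lem:abc} for $\kappa=h/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sqfree}]
Fix $z$, and on both sides impose the conditions involving $p^2$ only for $p\le z$. The two truncated events depend on the matrix modulo a fixed integer, so the first probability converges to the second as $n\to\infty$. Now let $z\to\infty$. The truncation error tends to zero on the left by Proposition~\ref{prop:tail}, and on the right by \eqref{eq:beta}.
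\end{proof}

\section{Palindromic periods and fundamental discriminants}\label{sec:palindromes}

We now turn squarefree matrix coefficients into ideal classes. In this section $u_1=(1,0)$ and $u_2=(1,2)$, regarded as column vectors.

\begin{lem}\label{lem:factor}
Let $w$ be a word of even length, and put
\[
\widetilde w=1\,w\,1\,w^*,\qquad t=\tr g_{\widetilde w},\qquad t_{ij}=u_i\cdot g_wu_j.
\]
Then $t+2=t_{11}t_{22}$ and $t-2=t_{12}t_{21}$. If the four positive integers $t_{ij}$ are odd and squarefree, then the discriminant of $f_{\widetilde w}$ is fundamental.
\end{lem}

\begin{proof}
Let $U=\smat1102$ and $J=\smat0110$, so that $g_1=\frac12UJU^T$. The matrix $T=(t_{ij})$ equals $U^Tg_wU$ and has determinant $4$. Since $g_{\widetilde w}=g_1g_wg_1g_w^T$, we have
\begin{equation}\label{eq:conj}
U^{-1}g_{\widetilde w}U=\frac14JTJT^T=\frac14\begin{pmatrix}t_{11}t_{22}+t_{12}t_{21}&2t_{21}t_{22}\\2t_{11}t_{12}&t_{11}t_{22}+t_{12}t_{21}\end{pmatrix}.
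\end{equation}
Thus $2t=t_{11}t_{22}+t_{12}t_{21}$. Together with $t_{11}t_{22}-t_{12}t_{21}=4$, this proves the first assertion.

Suppose that the $t_{ij}$ are odd and squarefree. Then $t+2$ and $t-2$ are odd, and hence coprime. If $p^2\mid t^2-4$, then $p$ divides both $t_{11}$ and $t_{22}$, or both $t_{12}$ and $t_{21}$, and in either case $p^3\nmid t^2-4$. By \eqref{eq:conj}, $g_{\widetilde w}$ is then scalar modulo $p$. This means that $p$ divides the integer $e$ in the definition of $f_{\widetilde w}$. The discriminant $(t^2-4)/e^2$ is therefore odd and squarefree, so it is fundamental.
\end{proof}

For example, $w=12$ gives $T=\smat357{13}$ and the discriminant $1365=3\cdot5\cdot7\cdot13$.

A set $\BB$ of nonempty words is a \emph{code} if every concatenation of its elements determines the sequence of elements used. We will consider codes satisfying
\begin{equation}\label{eq:pressure}
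\sum_{b\in\BB}\norm{g_b}^{-s}>1
\end{equation}
for some $s>0$.

\begin{lem}\label{lem:measure}
Let $\BB$ be a code satisfying \eqref{eq:pressure}. There is a measure $\mu$ satisfying our standing assumptions and $h>s\lambda$, whose support consists of $I$ and of matrices $g_w$, with $w$ a concatenation of words of $\BB$ of even total length.
\end{lem}

\begin{proof}
We may assume that $\BB$ is finite. Let $\theta_0$ and $\theta_1$ be the contributions to \eqref{eq:pressure} of the words of even and of odd length. For an even integer $k$, let $\mathcal S$ be the set of words $w=b_1\cdots b_k$ of even length with all $b_i\in\BB$. Put $R_w=\prod_i\norm{g_{b_i}}$, so that $R_w\ge\norm{g_w}\ge1$. Then
\[
\Theta:=\sum_{w\in\mathcal S}R_w^{-s}=\frac{(\theta_0+\theta_1)^k+(\theta_0-\theta_1)^k}2,
\]
and we fix $k$ so large that $\Theta>1$. Define
\[
\pi(w)=\frac{R_w^{-s}}\Theta,\qquad\mu=\frac12\delta_I+\frac12\sum_{w\in\mathcal S}\pi(w)\delta_{g_w}.
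\]
The matrices $g_w$, $w\in\mathcal S$, freely generate a semigroup, and there are at least two of them because $\Theta>1$. Hence $\Gamma$ is not virtually cyclic. Once we know which steps are equal to $I$, the product $\gamma_n$ determines all the other steps. Therefore
\[
h\ge\frac12H(\pi)=\frac12\log\Theta+\frac s2\sum_{w\in\mathcal S}\pi(w)\log R_w>s\,\E\log\norm{\omega_1}\ge s\lambda.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:fields}
Let $\BB$ be a code satisfying \eqref{eq:pressure}, and let $j_0\ge1$. Assume either that $s\ge2/3$ or that the $abc$ conjecture holds. Then, for all large $X$, at least $X^{s/4}$ real quadratic fields of discriminant at most $X$ have a class with a period of the form
\[
1\,w\,1\,w^*,\qquad w=b_1\cdots b_k1^j,\qquad k\ge1,\quad b_i\in\BB,\quad j\ge j_0.
\]
\end{prop}

\begin{proof}
Take $\mu$ from Lemma~\ref{lem:measure}, so that Theorem~\ref{thm:sqfree} applies. Put $r=(6q_0)^2$. Choose $j\ge j_0$ congruent to $6$ modulo the order of $g_1$ in $\GL_2(\Z/r\Z)$. This order is even because $\det g_1=-1$, so $j$ is even. We have $\gamma_ng_1^j=g_w$ for a random word $w$ of even length, which has the required form unless $\gamma_n=I$.

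We first check the local conditions for the numbers $t_{ii'}=u_i\cdot\gamma_n(g_1^ju_{i'})$. Since $g_1^6=\smat{13}885$, the congruence $\gamma_n\equiv I\spmod r$ implies
\[
\begin{pmatrix}t_{11}&t_{12}\\t_{21}&t_{22}\end{pmatrix}\equiv\begin{pmatrix}13&29\\29&65\end{pmatrix}\spmod r.
\]
In that case all four numbers are odd, and none is divisible by $p^2$ for a prime $p\mid r$. The primes $p\nmid r$ are independent under the Haar measure. By Theorem~\ref{thm:sqfree} and \eqref{eq:beta},
\[
\liminf_{n\to\infty}\Pr(\text{all $t_{ii'}$ are odd and squarefree})\ge\Pr\big(\gamma_\infty\equiv I\spmod r\big)\prod_{p\ge5}\Big(1-\frac4{p(p+1)}\Big)>0.
\]

Choose $\lambda'>\lambda$ and $h'<h$ with $h'>s\lambda'$. By Fact~\ref{fact:typical}, with probability tending to $1$ we have $\norm{\gamma_n}\le e^{\lambda'n}$ and $\mu^{*n}(\gamma_n)\le e^{-h'n}$. Hence there are $\gg e^{h'n}$ distinct words $w$ of the required form for which $\norm{g_w}\ll e^{\lambda'n}$ and all $t_{ii'}$ are odd and squarefree. By Lemma~\ref{lem:factor}, each of them gives a class with period $\widetilde w$ in the field $\Q(\sqrt{t^2-4})$. Here $t\ll e^{2\lambda'n}$, so the discriminant of the field is $O(e^{4\lambda'n})$.

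It remains to bound the number of words that give the same field. The number $(t+\sqrt{t^2-4})/2$ is a unit, and a fundamental unit is at least $\phi$. So each field arises from $O(n)$ values of $t$. By Lemma~\ref{lem:factor}, each $t$ arises from at most $\tau(t+2)\tau(t-2)\le e^{o(n)}$ matrices $(t_{ii'})$, and this matrix determines $w$. We thus obtain $e^{h'n-o(n)}$ distinct fields of discriminant $O(e^{4\lambda'n})$. Given $X$, take the largest $n$ for which this bound on the discriminant is at most $X$. The result follows because $h'/4\lambda'>s/4$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We need a set of periods with small Markov value that is large enough for Proposition~\ref{prop:fields}. A \emph{run} is a maximal block of equal digits.

\begin{lem}\label{lem:304}
Let $\cc$ be a class whose periodic sequence consists of $1$s and $2$s. Suppose that every run of $2$s has length at least $2$, and that every run of $1$s has length $2$ or at least $4$. Then $\mk(\cc)<3.04$.
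\end{lem}

\begin{proof}
We use Fact~\ref{fact:perron}. A position with $a_i=1$ contributes less than $3$. By a \emph{tail} we mean a number $[0;a_{i\pm1},a_{i\pm2},\dots]$ with $a_i=2$.

We claim that every tail is smaller than $0.62$. A tail whose first digit is $2$ is smaller than $1/2$. Any other tail begins with a complete run of $1$s. According to whether this run has length $2$, length $4$, or length at least $5$, the tail equals
\[
[0;1,1,z]=\frac{z+1}{2z+1},\qquad[0;1^4,z]=\frac{3z+2}{5z+3},\qquad\text{or}\qquad[0;1^5,z]=\frac{5z+3}{8z+5}.
\]
In the first two cases $z>2$ and the function is decreasing, so the tail is smaller than $3/5$ or $8/13$ respectively. In the last case the expansion of $z$ begins with $1$ or with $2,2$, so $z<5/2$. The function is now increasing, and the tail is smaller than $31/50$. This proves the claim.

A tail whose first digit is $2$ has the form $1/(2+1/z)$, where $z<2.62$ by the claim. It is therefore smaller than $0.42$. If $a_i=2$, then at least one neighbour of $a_i$ equals $2$. The position thus contributes less than $2+0.62+0.42=3.04$.
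\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set
\[
\BB=\{1^a2^b:\ a=2\text{ or }a\ge4,\ \ b\ge2\}
\]
is a code, since a concatenation is decoded by reading its runs. Put $x=\phi^{-2/3}$ and $y=(1+\sqrt2)^{-2/3}$. From $x^3=\phi^{-2}>0.3819$ and $y^3=(1+\sqrt2)^{-2}>0.1715$ we get $x>0.725$ and $y>0.555$. The norm is submultiplicative, so
\[
\sum_{w\in\BB}\norm{g_w}^{-2/3}\ge\Big(x^2+\frac{x^4}{1-x}\Big)\frac{y^2}{1-y}>1.53\cdot0.69>1.
\]
We may therefore apply Proposition~\ref{prop:fields} with $s=2/3$ and $j_0=2$. It gives at least $X^{1/6}$ fields having a class with period $1\,w\,1\,w^*$, where $w=b_1\cdots b_k1^j$.

Suppose that $b_1$ begins with a run $1^a$. In the periodic sequence, the two inserted letters $1$ lie in runs of lengths $2a+1\ge5$ and $2j+1\ge5$. Every other run is a run of one of the $b_i$. Hence Lemma~\ref{lem:304} applies, and the theorem follows.
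\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
The bound $A=1$ allows only the field $\Q(\sqrt5)$. For $A=2$, note that
\begin{equation}\label{eq:104}
\phi^{-1.04}+(1+\sqrt2)^{-1.04}>0.606+0.399>1,
\end{equation}
and apply Proposition~\ref{prop:fields} with $\BB=\{1,2\}$ and $s=1.04$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abc}]
Let $a$ be large. The code $\BB=\{1^a22,\,1^{a+1}22\}$ satisfies \eqref{eq:pressure} for all small $s>0$, and we apply Proposition~\ref{prop:fields} with $j_0=a$. In the resulting periods, every run of $2$s has length exactly $2$ and every run of $1$s has length at least $a$. In Fact~\ref{fact:perron}, a digit $1$ contributes less than $3$, and a digit $2$ contributes
\[
2+[0;1^a,\dots]+[0;2,1^a,\dots].
\]
As $a\to\infty$, this tends uniformly to $2+\phi^{-1}+(2+\phi^{-1})^{-1}=3$. It is therefore smaller than $c$ when $a$ is large enough.
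\end{proof}

For Corollary~\ref{cor:P2} we use the following case of the weighted linear sieve of Greaves \cite[Chapter 5]{Gre}.

\begin{fact}\label{fact:greaves}
Fix $d_0<1.955$, $\eta>0$, and a multiplicative function $\psi$ with $0\le\psi(p)<1$ and $\psi(p)=1/p+O(1/p^2)$. Let $(\alpha_m)$ be nonnegative weights supported on $1\le m\le Q^{d_0}$, and suppose that for some $A>0$,
\[
\sum_{\substack{q\le Q\\q\text{ squarefree}}}\Big|\sum_{m\equiv0\spmod q}\alpha_m-A\psi(q)\Big|\ll AQ^{-\eta}.
\]
If $Q$ is large, then the integers with at most two distinct prime factors have total weight $\gg A/\log Q$.
\end{fact}

\begin{proof}[Proof of Corollary~\ref{cor:P2}]
By \eqref{eq:104} and Lemma~\ref{lem:measure}, there is a measure $\mu$ with $h>1.04\lambda$ such that $\gamma_n$ is always the matrix of a word in $1$ and $2$. Take $u=v=(1,0)$, so that $\xi_n$ is the denominator of the corresponding continued fraction. Choose $\eps>0$ with $\lambda+\eps<1.93(h/2-\eps)$. In the notation of Theorem~\ref{thm:level}, the weights
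\[
\alpha_m=\Pr_n\big(\xi_n=m,\ \gamma_n\equiv I\spmod{q_0}\big)
\]
are supported on $1\le m\le Q^{1.93}$. That theorem gives the hypothesis of Fact~\ref{fact:greaves} with $A=\Pr(\gamma_\infty\equiv I\spmod{q_0})$. The local densities are $\psi(p)=1/(p+1)$ for $p\nmid q_0$, and $\psi(p)=0$ for $p\mid q_0$.

Hence $\xi_n$ has at most two distinct prime factors with probability $\gg1/n$. On the other hand, only finitely many words have denominator below a given bound, and each occurs with probability at most $\rho^n$. So the denominators obtained in this way are unbounded.
\end{proof}

\end{document}
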